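\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand\RR{{\mathbb R}}
\newcommand\cA{{\mathcal A}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cH{{\mathcal H}}
\newcommand\cK{{\mathcal K}}
\newcommand\cT{{\mathcal T}}
\newcommand\jp[1]{\langle #1\rangle}
\newcommand\one{{\mathbf 1}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Div}{Div}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Global existence in the critical Lebesgue space]
{The Boltzmann equation without angular cutoff in the whole space: global existence in the critical Lebesgue space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global weak solutions of the non-cutoff Boltzmann equation in the whole space, for data that are close to a Maxwellian in relative entropy and in a velocity-weighted $L^3$ norm. No derivative and no pointwise bound is required. The result holds for all $\gamma\ge0$ and $0<s<1$, and the exponent $3$ is optimal. For $-3/2<\gamma<0$ it holds with $L^3\cap L^{9/(3+2\gamma)}$ in place of $L^3$. The proof applies compensated integrability to a power of the perturbation.
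\end{abstract}

\maketitle

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{BE}
\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad F|_{t=0}=F_0\ge0,\qquad x,v\in\RR^3,
\end{equation}
where, with the usual notation for the arguments,
\[
Q(G,F)=\int_{\RR^3}\int_{\mathbb S^2}B\,(G'_*F'-G_*F)\,d\sigma dv_*,\qquad
v',\,v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma .
\]
Let $\theta$ be the angle between $v-v_*$ and $\sigma$. The cross-section is supported in $\theta\le\pi/2$, and there it satisfies
\begin{equation}\label{kernel}
B=|v-v_*|^\gamma b(\cos\theta),\qquad C_b^{-1}\theta^{-2-2s}\le b(\cos\theta)\le C_b\theta^{-2-2s},\qquad 0<s<1 .
\end{equation}
We look for solutions $F=\mu+f$ near $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$.

For $\gamma+2s>0$, Alexandre, Morimoto, Ukai, Xu and Yang \cite{AMUXY} proved global existence when $g_0=\mu^{-1/2}f_0$ is small in a weighted space $H^6(\RR^6)$. Gressman and Strain \cite{GS} treated the torus independently. The regularity in $x$ was later lowered to $B^{3/2}_{2,1}$ in \cite{MS} and to the Wiener algebra in \cite{DLSS}. Data small in weighted $L^\infty$ spaces were treated on the torus in \cite{AMSY,SS}, and polynomial tails in the whole space in \cite{CG,CDL}. All these spaces control the perturbation uniformly in $x$. More recently, Chen, Nguyen and Yang \cite{CNY} proved well-posedness for data small in a critical anisotropic norm, and Deng and Sakamoto \cite{DS} proved a conditional uniqueness theorem in which one of the two solutions is only in $L^2\cap L^r$, with $r$ large. For large data there are renormalized solutions \cite{AV,LN}, which carry no $L^q$ bound with $q>1$. As far as we know, none of these works gives global existence and stability for general small data in a Lebesgue space with finite exponent.

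The transformation $F\mapsto\lambda F(\lambda t,\lambda x,v)$ preserves the equation and the $L^3(\RR^6)$ norm, so the natural exponent is $3$. With angular cutoff and near vacuum, theories in $L^3$ are due to Ars\'enio \cite{Ars} and to He and Jiang \cite{HJ}. With cutoff and near $\mu$, bounded data of large amplitude and small entropy were treated in \cite{DHWY}. The purpose of this paper is to reach $L^3$ near $\mu$ without cutoff.

We use the weights
\[
W(v)=\jp v^{\,k+\kappa\log\jp v},\qquad \jp v=(1+|v|^2)^{1/2},\qquad \kappa\in\{0,1\}.
\]
The main case is the polynomial weight $\kappa=0$. The case $\kappa=1$ has the same proof and gives a stronger form of optimality. For functions of $v$ alone we write
\[
|f|_{q,m}=\|\jp v^mf\|_{L^q(\RR^3)},\qquad |f|_q=|f|_{q,0},\qquad
[f]=\sup_v\,e^{\jp v}\sum_{j\le2}|\nabla_v^jf(v)| .
\]
The relative entropy and the entropy production are
\[
\cH(F)=\iint\Big(F\log\frac F\mu-F+\mu\Big)dxdv,\qquad
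D(F)=\frac14\iiint B\,(F'F'_*-FF_*)\log\frac{F'F'_*}{FF_*}\,d\sigma dv_*dv .
\]

A \emph{weak solution} is a function $F=\mu+f\ge0$ with the following properties. First, $Wf$ is weakly continuous in $t\ge0$ with values in $L^q(\RR^6)$, for some $2\le q<\infty$. Second, \eqref{BE} holds in the sense of distributions, with
\[
\int Q(F,F)\chi\,dv=\iint FF_*\,\cA\chi\,dvdv_*,\qquad \cA\chi=\int_{\mathbb S^2}B\,(\chi'-\chi)\,d\sigma,
\]
where the azimuth of $\sigma$ is integrated first. Third,
\begin{equation}\label{entropy}
\cH(F(t))+\int_0^t\!\!\int D(F)\,dxd\tau\le\cH(F_0),\qquad t\ge0 .
\end{equation}
A distributional solution $G$ on $[0,T]$ is called \emph{regular} if $[G-\mu]\in L^\infty(0,T;L^3\cap L^\infty(\RR^3_x))$. Finally, set
\[
p=3\quad\text{if }\gamma\ge0,\qquad p=\frac9{3+2\gamma}\quad\text{if }-\tfrac32<\gamma<0,\qquad
\cE(f)=\|Wf\|_{L^3(\RR^6)}^3+\|Wf\|_{L^p(\RR^6)}^p .
\]

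\begin{theo}\label{main}
Assume \eqref{kernel} with $\gamma>-3/2$. There is $k_0$ such that, for $k\ge k_0$ and $\kappa\in\{0,1\}$, there are $\varepsilon_0,C>0$ with the following property. If $F_0=\mu+f_0\ge0$ and $\cE(f_0)+\cH(F_0)\le\varepsilon_0$, then \eqref{BE} has a global weak solution $F=\mu+f$ such that
\begin{align}
\sup_{t\ge0}\cE(f(t))&\le2\,\cE(f_0)+C\,\cH(F_0)^{3/2},\label{stab}\\
\int_0^\infty\!\!\int|Wf|_{2,-1}^4\,dxdt&\le C\big(\cE(f_0)+\cH(F_0)^{3/2}\big)^{4/3}.\label{stri}
\end{align}
If $G$ is a regular solution on $[0,T]$ with the same datum, then $F=G$ on $[0,T]$.
\end{theo}

The next theorem shows that $3$ cannot be replaced by a smaller exponent. So for $\gamma\ge0$ the threshold in Theorem \ref{main} is exact.

\begin{theo}\label{sharp}
Assume \eqref{kernel} with $\gamma>-3/2$. Let $k\ge k_0$, $2\le q<3$ and $\delta,\delta'>0$. Let $K>0$ be arbitrary if $\kappa=1$, and let $K=ck$ if $\kappa=0$, where $c>0$ is an absolute constant. Then there is $0\le f_0\in C_c^\infty(\RR^6)$, with $\|Wf_0\|_{L^q}=\delta$ and $\cH(\mu+f_0)\le\delta'$, such that every weak solution with datum $\mu+f_0$ satisfies
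\[
\sup_{0\le t\le\delta'}\|Wf(t)\|_{L^q}\ge K\delta .
\]
\end{theo}

Thus for $\kappa=1$ there is norm inflation in $L^q$. For $\kappa=0$ and large $k$, the analogue of \eqref{stab} in $L^q$ is false.

\begin{rema}
If $f_0=\mu^{1/2}g_0$, then $\cH(F_0)\le\|g_0\|_{L^2}^2$. Hence Theorem \ref{main} applies when $F_0\ge0$ and $g_0$ is small in $L^2\cap L^p(\RR^6)$, with no weight. In the Sobolev scale, $H^6$ is replaced by $H^1(\RR^6)$ for $\gamma\ge0$, and by $H^{1-4\gamma/3}(\RR^6)$ for $\gamma<0$. The initial density may be unbounded, and it may vanish on an open set. The solutions of \cite{AMUXY} are regular, because $[\mu^{1/2}g]\lesssim\|g\|_{H^4_v}$. So ours coincide with them when both theorems apply.
\end{rema}

\begin{rema}
We do not prove uniqueness among weak solutions, smoothing, or propagation of the weight $\mu^{-1/2}$. For $\gamma<0$ we do not claim that $p$ is optimal. The range $\gamma>-3/2$ contains some soft potentials and every inverse power law with $\gamma+2s>0$. It contains the whole range of \cite{AMUXY} if $s\le3/4$. The corner $s>3/4$, $-2s<\gamma\le-3/2$ is not covered.
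\end{rema}

The idea is as follows. For $\gamma\ge0$, collisions produce $|Wf|^3$ at a rate that is quartic in $f$. A perturbation concentrated in velocity is only spread out by collisions, so this rate involves only the $L^2_v$ norm of $f$. That norm is controlled by the determinant of a $4\times4$ matrix of moments of $|Wf|^3$. Serre's compensated integrability \cite{Se1,Se2} bounds the determinant with exactly the power needed. It uses only moments of the equation, so the singularity of $b$ causes no loss of derivatives. The linear part of the equation would cause growth in time, and we control it by the entropy production. Serre applied his inequality to the moments of $F$; here it is applied to those of $|Wf|^3$ and $|Wf|^p$.

Section 2 contains the estimates on the collision operator. A truncated equation is solved in Section 3. Theorems \ref{main} and \ref{sharp} are proved in Sections 4 and 5.

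\section{Functional estimates on the collision operator}

In this section all functions depend on $v$ only. We work with the bounded kernels
\[
B_n=\Phi_n(|v-v_*|)\,b_n,\qquad \Phi_n(y)=\min(y^\gamma,n),\qquad b_n=\min(b,n),
\]
and write $Q_n,D_n,\cA_n$ for the corresponding objects. Unless stated otherwise, constants may depend on $B$ and $k$, but not on $n$. The letter $m$ denotes an exponent depending only on $\gamma$ and $s$. It may increase from line to line, and $k_0$ is taken large compared with its final value. Put $\gamma_0=\min(\gamma,0)$, $\gamma_+=\max(\gamma,0)$, $s_\theta=\sin\frac\theta2$ and $c_\theta=\cos\frac\theta2$.

\subsection{Preliminaries}
Let $\alpha$ be the azimuth of $\sigma$ around $v-v_*$, and let $\Av$ be the mean over $\alpha$. For a suitable origin of $\alpha$,
\begin{equation}\label{vprime}
\jp{v'}^2=c_\theta^2\jp v^2+s_\theta^2\jp{v_*}^2+2c_\theta s_\theta|v\wedge v_*|\cos\alpha,
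\qquad\text{hence}\quad \jp{v'}\le\jp v+s_\theta\jp{v_*}.
\end{equation}
Since $|v'-v|=s_\theta|v-v_*|$ and $\Av(v'-v)=s_\theta^2(v_*-v)$, we have
\begin{equation}\label{taylor}
|\Av(\chi'-\chi)|\le s_\theta^2\big(|v-v_*|\,|\nabla\chi(v)|+|v-v_*|^2\sup|\nabla^2\chi|\big),
\end{equation}
with the supremum taken over the segments $[v,v']$. For fixed $\theta$, the regular and singular changes of variables \cite{ADVW} read
\begin{align}
\int\Phi(|v-v_*|)\Av u'\,dv&=c_\theta^{-3}\int\Phi(|v-v_*|/c_\theta)\,u\,dv,\label{reg}\\
\int\Phi(|v-v_*|)\Av u'\,dv_*&=s_\theta^{-3}\int\Phi(|v-v_*|/s_\theta)\,u_*\,dv_* .\label{sing}
\end{align}
For $\lambda\ge1$ we have $\lambda^{\gamma_0}\le\Phi_n(\lambda y)/\Phi_n(y)\le\lambda^{\gamma_+}$. So \eqref{reg} gives the cancellation lemma of \cite{ADVW}: for fixed $v_*$ and any $0\le\tilde b(\theta)\le b_n$,
\begin{equation}\label{canc}
\Big|\iint\Phi_n\tilde b\,(u'-u)\,d\sigma dv\Big|\le C\int\Phi_n|u|\,dv,
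\end{equation}
with $C$ depending only on $B$. Since $\gamma>-3/2$,
\begin{equation}\label{conv}
\int|v-v_*|^\gamma|A_*|\,dv_*\lesssim\jp v^{\gamma_+}|A|_{2,m}.
\end{equation}
From \eqref{vprime} and the definition of $W$,
\begin{equation}\label{weights}
\begin{cases}
W'\lesssim W&\text{if }s_\theta\jp{v_*}\le\jp v^{1/2},\\
W'\lesssim\jp v^5W&\text{if }s_\theta\jp{v_*}\le10\jp v,\\
W'\le(\tfrac{11}{10}s_\theta)^kW_*&\text{if }s_\theta\jp{v_*}\ge10\jp v .
\end{cases}
\end{equation}
Note that $\frac{11}{10}s_\theta\le\frac45$. In all cases $W'\lesssim\jp{v_*}^{10}W+s_\theta^kW_*$. By duality, H\"older's inequality, \eqref{reg} and \eqref{sing}, it follows that for $q\in\{3,p\}$,
\begin{equation}\label{bilin}
|WQ_n(A_1,A_2)|_q\le C_n\big(|A_1|_{1,10}|WA_2|_q+|WA_1|_q|A_2|_1\big).
\end{equation}
The same bound holds for the gain and loss parts separately, which justifies the manipulations below.

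The first lemma is a Young inequality for the gain term, of the type studied in \cite{ACG}.

\begin{lemm}\label{tri}
For $A,U\ge0$,
\[
\iiint_{\theta\le\pi/2}s_\theta^3\,|v-v_*|^{\gamma_0}A_*UU'\,d\sigma dvdv_*\lesssim|A|_{2p/3}\,|U|_{4/3}^2 .
\]
\end{lemm}

\begin{proof}
Put $a=A^{2p/3}$ and $u=U^{4/3}$, and normalize so that $\int a=\int u=1$. With $\nu=3/(4p)$ and $\vartheta=\frac34+\nu=1+\gamma_0/6$,
\[
A_*UU'=(a_*u)^\nu(a_*u')^\nu(uu')^{3/4-\nu}\le(a_*u)^\vartheta+(a_*u')^\vartheta+(uu')^\vartheta .
\]
Apply \eqref{reg} to the second term and \eqref{sing} to the third. The integral is then bounded by a constant times $\iint|v-v_*|^{\gamma_0}(a_*^\vartheta+u_*^\vartheta)u^\vartheta$. This is $O(1)$ by Fubini's theorem if $\gamma_0=0$. If $\gamma_0<0$ it is $O(1)$ by the Hardy--Littlewood--Sobolev inequality, since $2\vartheta+|\gamma_0|/3=2$.
\end{proof}

From now on $q\in\{3,p\}$ and $\beta(y)=|y|^{q-2}y$. A function $\varphi(v)$ is \emph{admissible} if
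\[
|\nabla^j(\varphi-1)|\le\tfrac12\jp v^{-1-j},\qquad j=0,1,2,
\]
and we then set $\omega=\varphi W^q$. Given $R\ge2$, call $(v,v_*)$ \emph{far} if $\jp v\ge R\jp{v_*}^4$, and \emph{near} otherwise. Split the collisions into
\[
\Omega_1=\{\text{far}\}\cup\big\{s_\theta\le(R\jp{v_*})^{-1/(1-s)}\big\},\qquad
\Omega_3=\{s_\theta\jp{v_*}\ge10\jp v\},\qquad \Omega_2=(\Omega_1\cup\Omega_3)^c .
\]
These sets do not depend on $\alpha$. On $\Omega_1$ we have $s_\theta\jp{v_*}\le\jp v^{1/2}$, so they are disjoint. Moreover,
\begin{equation}\label{off}
\jp v+\jp{v'}+s_\theta^{-1}\le C_R\jp{v_*}^m\quad\text{on }\Omega_2\cup\Omega_3 .
\end{equation}
The next lemma is of Povzner type. See \cite{HTT,AMSY} for this use of large weights without cutoff.

\begin{lemm}\label{pov}
Let $\Lambda=\int b_n(1-c_\theta^{(k-1)q})\,d\sigma$. If $R$ is large, depending on $k$, then for all $v,v_*$ and all admissible $\varphi$,
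\[
\int\one_{\Omega_1}b_n(\omega'-\omega)\,d\sigma\le W^q\big(1-\Lambda\one_{\rm far}\big).
\]
\end{lemm}

\begin{proof}
Write $W^q=V(\jp v^2)$, where $V(y)=\exp q(\frac k2\log y+\frac\kappa4\log^2y)$. The function $y^{-(k-1)q/2}V(y)$ is nondecreasing for $y\ge1/2$. In particular $V(c_\theta^2\jp v^2)\le c_\theta^{(k-1)q}W^q$. Put $L=1+\log\jp v$ and $\bar v=\jp v+\jp v^{1/2}$. For $j=1,2$, $\frac12\le y\le\bar v^2$ and $\jp w\le\bar v$, we have
\[
|V^{(j)}(y)|\lesssim L^2\jp v^{-2j}W^q(v),\qquad |\nabla^j(\omega-W^q)(w)|\lesssim L^2\jp v^{-1-j}W^q(v).
\]
By \eqref{vprime}, on $\Omega_1$ the quantity $\jp{v'}^2-c_\theta^2\jp v^2$ is at most $3s_\theta\jp v\jp{v_*}$ in absolute value, and its mean is $s_\theta^2\jp{v_*}^2$. Expand $V$ to second order at $c_\theta^2\jp v^2$, and apply \eqref{taylor} to $\omega-W^q$. This gives
\[
\Av(\omega'-\omega)\le W^q\big(c_\theta^{(k-1)q}-1+Cs_\theta^2\jp{v_*}^2\jp v^{-1/2}\big)\quad\text{on }\Omega_1,
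\]
with $C$ independent of $R$. For far pairs, $\jp{v_*}^2\jp v^{-1/2}\le R^{-1/2}$. For near pairs, $\int\one_{\Omega_1}b\,s_\theta^2\,d\sigma\lesssim(R\jp{v_*})^{-2}$. The lemma follows.
\end{proof}

\subsection{The main upper bound}
The following estimate needs no lower bound on $F$ beyond $F\ge0$. Its proof combines convexity with the cancellation lemma, as in the homogeneous $L^q$ theory \cite{DM}.

\begin{prop}\label{key}
There are $k_0,n_0$ such that the following holds for $k\ge k_0$, $n\ge n_0$ and admissible $\varphi$. Let $F=G+r\ge0$ with $h=Wr\in L^q$, and let $[G]+[\pi]<\infty$. Put
\[
\psi=\omega\,\beta(r+\pi),\qquad Y=\iint\Phi_n(|v-v_*|)F_*|h|^q\,dvdv_* .
\]
Then
\begin{align*}
\int\big(Q_n(F,r)+Q_n(r,G)\big)\psi\,dv\le{}&-Y+C|F|_{2p/3,m}\big(|h|_{2q/3,-2}^q+[\pi]^{q-1}|r|_{1,m}\big)\\
&+C[G]\big(|r|_{2,m}|r|_{q-1}^{q-1}+[\pi]^{q-1}|r|_{1,m}\big).
\end{align*}
\end{prop}

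\begin{proof}
We use $\int Q_n(A_1,A_2)\psi\,dv=\int B_n(A_1)_*A_2(\psi'-\psi)$, where integrals containing $B_n$ are taken over $(v,v_*,\sigma)$.

\emph{Step 1: the term $Q_n(F,r)$.} Define
\[
\Psi(v,y)=\tfrac1q\omega(v)\big(|y+\pi(v)|^q-|\pi(v)|^q\big),\qquad \Theta(v,y)=\Psi(v,y)-\tfrac1q\omega(v)|y|^q .
\]
Then $\Psi$ is convex in $y$, and $\psi=\partial_y\Psi(v,r)$. Let $e=[\pi]|r|^{q-1}+[\pi]^{q-1}|r|$. Since $q\ge3$, and since the exponential in $[\pi]$ dominates $\omega$ and its derivatives,
\begin{equation}\label{theta}
\sup_{w\in\RR^3}|\nabla_w^j\Theta(w,r(v))|\lesssim e(v),\qquad j=0,1,2 .
\end{equation}
The function $\Xi=r\psi-\Psi(v,r)=(q-1)\,\omega\int_0^r\tau|\tau+\pi|^{q-2}d\tau$ satisfies
\[
c_q\,\omega|r|^q\le\Xi\le C_q|h|^q+Ce,
\]
where $c_q,C_q>0$ depend only on $q$. We have
\[
\int Q_n(F,r)\psi\,dv=\int B_nF_*(\Xi'-\Xi)+\int B_nF_*J,\qquad J=r\psi'-\Xi'-\Psi(v,r).
\]
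By \eqref{canc}, the first integral is at most $C_0Y+C\iint\Phi_nF_*e$, where $C_0$ does not depend on $k$ or $R$.

On $\Omega_1$ we use convexity, which gives $r\psi'-\Xi'\le\Psi(v',r)$. Hence
\[
J\le\tfrac1q(\omega'-\omega)|r|^q+\Theta(v',r)-\Theta(v,r)\quad\text{on }\Omega_1,
\]
where $r=r(v)$. We bound these terms by Lemma \ref{pov}, \eqref{taylor} and \eqref{theta}.

Outside $\Omega_1$ we use $-\Psi(v,r)\le-\frac1{2q}|h|^q+Ce$. On $\Omega_2$ we also have
\[
r\psi'-\Xi'\le\omega'\big(C|r||r'|^{q-1}-c_q|r'|^q\big)+Ce\le C\jp v^m|h|^{q/2}|h'|^{q/2}+Ce .
\]
Indeed, the bracket is positive only if $|r'|\lesssim|r|$, and $W'\lesssim\jp v^5W$ by \eqref{weights}. By \eqref{off}, all powers of $\jp v$, $\jp{v'}$ and $s_\theta^{-1}$ can be moved onto $F_*$. Lemma \ref{tri}, with $U=|\jp v^{-2}h|^{q/2}$, then gives
\[
\int_{\Omega_2}B_nF_*\jp v^m|h|^{q/2}|h'|^{q/2}\lesssim|F|_{2p/3,m}|h|_{2q/3,-2}^q .
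\]
On $\Omega_3$ we drop $-\Xi'$ and keep $r\psi'$ for Step 3.

All the terms containing $e$ add up to at most $C\iint\Phi_nF_*\jp v^2\jp{v_*}^me$. For $A\ge1$, Young's inequality gives $Ae\le|r|^q+CA^{q-1}[\pi]^{q-1}|r|$. By \eqref{conv}, these terms are therefore at most $Y+C[\pi]^{q-1}|F|_{2p/3,m}|r|_{1,m}$.

It remains to collect the negative terms. For far pairs the coefficient of $\Phi_nF_*|h|^q$ is $-\Lambda/q$. For near pairs it is at most $-\frac1{2q}\int_{s_\theta>1/R}b_n\,d\sigma$. Since $b$ is not integrable, both are at most $-(C_0+4)$ once $k$, $n$ and $R$ exceed thresholds depending only on $B$. We fix such an $R$ for which Lemma \ref{pov} holds. Then
\begin{equation}\label{step1}
\int Q_n(F,r)\psi\,dv\le\int_{\Omega_3}B_nF_*r\psi'-2Y+C|F|_{2p/3,m}\big(|h|_{2q/3,-2}^q+[\pi]^{q-1}|r|_{1,m}\big).
\end{equation}

\emph{Step 2: the term $Q_n(r,G)$.} Put $\cK=\iint\Phi_n|r_*|\jp{v_*}^2e^{-\jp v/12}|\psi|\,dvdv_*$. We claim that
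\begin{equation}\label{step2}
\int Q_n(r,G)\psi\,dv\le\int_{\Omega_3}B_nr_*G\psi'+C[G]\,\cK .
\end{equation}
On the set $s_\theta\jp{v_*}\le1$, write $G(\psi'-\psi)=(G\psi)'-G\psi+(G-G')\psi'$. The difference $(G\psi)'-G\psi$ is handled by \eqref{canc}. For the last term, take $v'$ as the variable, as in \eqref{reg}. For fixed $v_*$, $\theta$ and $v'$, the point $v$ is uniformly distributed on a circle with centre $v'$ and radius $\tan\frac\theta2\,|v'-v_*|$, and $|v-v_*|$ is constant on this circle. Every $w\in[v,v']$ satisfies $|w|\ge|v'|/4-2$, because $|v-v'|\le s_\theta|v|+1$ and $|v'|\le|v|+1$. So the mean of $G-G'$ over the circle is
\[
O\big([G]\,s_\theta^2|v'-v_*|^2e^{-\jp{v'}/4}\big),
\]
and this part contributes $O([G]\cK)$.

On the set $s_\theta\jp{v_*}>1$, which contains $\Omega_3$, the integral of $b$ is $O(\jp{v_*}^2)$. So the loss term is $O([G]\cK)$. Outside $\Omega_3$ we have $|G|\le[G]e^{-\jp{v'}/11}$, so the gain term there is $O([G]\cK)$ by \eqref{reg}. This proves \eqref{step2}. Furthermore, by \eqref{conv},
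\[
\cK\lesssim|r|_{2,m}|r|_{q-1}^{q-1}+[\pi]^{q-1}|r|_{1,m}.
\]

\emph{Step 3: the set $\Omega_3$.} We add the two remaining integrals and use the identity
\[
F_*r+r_*G=r_*F+G_*r .
\]
By \eqref{weights}, on $\Omega_3$,
\[
F|r_*\psi'|\le C_q(\tfrac{11}{10}s_\theta)^kF\big(|h_*|^q+|h'|^q\big)+C[\pi]^{q-1}F|r_*| .
\]
By \eqref{sing} and the symmetry of $\Phi_n$ in $v,v_*$, the first term contributes at most
\[
2C_q\,Y\int b\,(\tfrac{11}{10}s_\theta)^ks_\theta^{-3-\gamma_+}\,d\sigma,
\]
which is at most $Y$ if $k_0$ is large. The second contributes $O([\pi]^{q-1}|F|_{2p/3,m}|r|_{1,m})$ by \eqref{conv}. Finally, on $\Omega_3$ we have $\jp{v_*}\ge\max(\jp{v'},10/s_\theta)$, so $|G_*|\le[G]e^{-\jp{v'}/2}e^{-5/s_\theta}$. By \eqref{sing}, the term $G_*r\psi'$ contributes $O([G]\cK)$. Together with \eqref{step1} and \eqref{step2}, this proves the proposition.
\end{proof}

\subsection{Use of the entropy production}
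For $F=\mu+f\ge0$ with $Wf\in L^3\cap L^p$, set
\[
N_q=|Wf|_{2q/3,-1},\qquad \cD=N_3^4+N_p^{4p/3}.
\]
The next lemma linearizes $D_n$ in the variable $\sqrt F$, a device familiar from the theory of hydrodynamic limits \cite{BGL}.

\begin{lemm}\label{maxw}
Fix $m$, and let $k\ge2m+5$. If $N_3$ is small enough, there is a Maxwellian $M$ such that
\[
[M-\mu]\lesssim N_3,\qquad |F-M|_{1,m}\lesssim D_n(F)^{1/2}+N_3^2 .
\]
\end{lemm}

\begin{proof}
Let $\Pi$ be the orthogonal projection in $L^2$ onto the span of $\sqrt\mu$, $v_j\sqrt\mu$, $|v|^2\sqrt\mu$. For $\zeta\in L^2$ put $\zeta^\perp=\zeta-\Pi\zeta$ and
\[
\cT\zeta=\sqrt{\mu'}\,\zeta'_*+\sqrt{\mu'_*}\,\zeta'-\sqrt\mu\,\zeta_*-\sqrt{\mu_*}\,\zeta=\cT\zeta^\perp .
\]
We use the coercivity of the linearized operator for the kernel $|v-v_*|^{\gamma_0}$, see \cite{Mou}:
\[
|\zeta^\perp|_{2,\gamma_0/2}^2\lesssim\iiint|v-v_*|^{\gamma_0}(\cT\zeta)^2\,d\sigma dvdv_* .
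\]
By symmetry we may restrict this integral to $\theta\le\pi/2$. The region $|v-v_*|\le\eta$ contributes $O(\eta^{3+\gamma_0})|\zeta^\perp|_{2,\gamma_0/2}^2$, which is absorbed for small $\eta$. So the inequality also holds for the kernel $\tilde\Phi=\min(1,|v-v_*|^\gamma)$. Note that $\tilde\Phi\lesssim B_n$.

Take $\zeta=\sqrt F-\sqrt\mu$. Then $\sqrt{F'F'_*}-\sqrt{FF_*}=\cT\zeta+\zeta'\zeta'_*-\zeta\zeta_*$. Since $4(\sqrt a-\sqrt{a'})^2\le(a-a')\log(a/a')$ and $\tilde\Phi\le1$, we get
\[
|\zeta^\perp|_{2,-1}\lesssim D_n(F)^{1/2}+|\zeta|_2^2 .
\]
Both $\zeta^2$ and $\sqrt\mu\,|\zeta|$ are at most $|f|$, and $|f|_{1,2m+2}\lesssim N_3$. Hence the coefficients of $\Pi\zeta$ are $O(N_3)$, and $|\zeta^\perp|_{2,m+1}\lesssim N_3^{1/2}$. By the Cauchy--Schwarz inequality,
\[
|\zeta|_{2,m/2}^2\lesssim N_3^2+N_3^{1/2}|\zeta^\perp|_{2,-1}.
\]
For small $N_3$ these two estimates give $|\zeta^\perp|_{2,-1}+|\zeta|_{2,m/2}^2\lesssim D_n(F)^{1/2}+N_3^2$.

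Now let $M=\mu\exp(2\mu^{-1/2}\Pi\zeta)$. Then $[M-\mu]\lesssim N_3$ and $|M-\mu-2\sqrt\mu\,\Pi\zeta|_{1,m}\lesssim N_3^2$. We conclude from $F=\mu+2\sqrt\mu\,\Pi\zeta+2\sqrt\mu\,\zeta^\perp+\zeta^2$.
\end{proof}

\begin{prop}\label{point}
For $k\ge k_0$, $n\ge n_0$, $q\in\{3,p\}$ and admissible $\varphi$,
\[
\int Q_n(F,F)\,\varphi W^q\beta(f)\,dv\le C\big(\cD+D_n(F)^{1/2}\cD^{1/2}\big).
\]
\end{prop}

\begin{proof}
Let $I$ be the left side, and let $\delta>0$ be a small constant.

Suppose first that $N_3+N_p\ge\delta$. Apply Proposition \ref{key} with $G=0$, $r=F$ and $\pi=-\mu$. Then
\[
I\lesssim(1+N_p)(1+N_q)^q\lesssim(1+N_p)^4+(1+N_q)^{4q/3}\lesssim1+\cD\lesssim\cD .
\]

Suppose now that $N_3+N_p<\delta$. Apply Proposition \ref{key} with $G=M$, $r=F-M$ and $\pi=M-\mu$, where $M$ is given by Lemma \ref{maxw}. Since $Q_n(M,M)=0$, its left side is $I$. We have
\[
|F|_{2p/3,m}+[M]\lesssim1,\qquad [\pi]+|r|_{1,m}\lesssim N_3 .
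\]
For small $\delta$,
\[
\int\Phi_nF_*\,dv_*\ge\int\tilde\Phi\,(\mu_*-|f_*|)\,dv_*\ge\jp v^{\gamma_0}(c-C|f|_{1,2})\gtrsim\jp v^{-q},
\]
so $Y\gtrsim|h|_{q,-1}^q$. Use H\"older's inequality outside a large ball, and interpolate between $L^1$ and $L^q$ inside it. This gives, for every $\eta>0$,
\[
|h|_{2q/3,-2}+|r|_{2,m}+|r|_{q-1}\le\eta|h|_{q,-1}+C_\eta|r|_1 .
\]
For small $\eta$, the terms in $|h|_{q,-1}$ are absorbed by $-Y$. What remains is
\[
I\le C|r|_1^q+CN_3^{q-1}|r|_{1,m}\le CN_3^2|r|_{1,m}\le CN_3^2\big(D_n(F)^{1/2}+N_3^2\big).\qedhere
\]
\end{proof}

\section{Existence for a truncated equation}

Write $\partial=\partial_t+v\cdot\nabla_x$. With a normalization in the spirit of \cite{DL}, we consider
\begin{equation}\label{approx}
\partial F=\lambda_nQ_n(F,F),\qquad \lambda_n=\Big(1+\frac{|WF|_p}n\Big)^{-1},\qquad
F|_{t=0}=\mu+\Big(1-\frac1n\Big)\one_{|x|\le n}f_0 .
\end{equation}
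The factor $\lambda_n\in(0,1]$ depends only on $(t,x)$.

\begin{prop}\label{exist}
Let $F_0=\mu+f_0\ge0$ with $\cE(f_0)+\cH(F_0)<\infty$. Then \eqref{approx} has a global solution $F_n=\mu+f_n\ge0$ such that
\[
Wf_n\in C([0,\infty);L^3\cap L^p),\qquad W\partial f_n\in L^\infty_{\rm loc}([0,\infty);L^3\cap L^p),
\]
and
\begin{equation}\label{entn}
\cH(F_n(t))+\int_0^t\!\!\int\lambda_nD_n(F_n)\,dxd\tau\le\cH(F_0).
\end{equation}
\end{prop}

\begin{proof}
By \eqref{bilin}, the map $f\mapsto\lambda_nQ_n(\mu+f,\mu+f)$ is globally Lipschitz for the norm $|W\cdot|_p$, and it vanishes at $0$. Write $Q_n(F,F)=Q_n(F,f)+Q_n(f,\mu)$ and use $\lambda_n|F|_{1,10}\le C_n$. This shows that the map also grows at most linearly in the norms $|W\cdot|_3$ and $|\cdot|_{1,2}$. Free transport is an isometry of the corresponding spaces of functions of $(x,v)$, and the truncated datum belongs to all three. Hence Picard iteration gives a global solution, for which $f_n$ and $\partial f_n$ are locally bounded in time in all three spaces.

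For $F\ge0$ the loss term is at most $C_nF$. So the equivalent iteration
\[
(\partial+C_n)F^{j+1}=C_nF^j+\lambda_n(F^j)Q_n(F^j,F^j)
\]
preserves nonnegativity, and $F_n\ge e^{-C_nt}\mu/n$. On $[0,T]$ we then have $|\log(F_n/\mu)|\le C_{n,T}\jp v^2+f_n^2$. Therefore $\log(F_n/\mu)\,\partial F_n$ is integrable. The chain rule along characteristics and the usual symmetrization give the entropy identity. Finally, $\cH(F_n(0))\le\cH(F_0)$ by convexity.
\end{proof}

\section{Global existence}

The aim of this section is the following uniform bound, from which Theorem \ref{main} is then deduced.

\begin{prop}[Energy estimate]\label{energy}
If $\varepsilon_0$ is small and $n\ge n_0$, then $f_n$ satisfies \eqref{stab}, and
\[
\int_0^\infty\!\!\int\cD(f_n)\,dxdt\le C\big(\cE(f_0)+\cH(F_0)^{3/2}\big)^{4/3}.
\]
\end{prop}

\subsection{Macroscopic estimate}
We use the following theorem of Serre \cite{Se1,Se2}. Let $T\in L^1(\RR^4)$ take values in the symmetric positive semidefinite $4\times4$ matrices, and assume that its row-wise divergence is a finite measure. Then
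\begin{equation}\label{serre}
\int_{\RR^4}(\det T)^{1/3}\le C\,\|\Div T\|_{\mathcal M}^{4/3}.
\end{equation}

\begin{lemm}\label{disp}
Let $0\le u\in C([t_1,t_2];L^1(\RR^6))$ with $\partial u\in L^1$. Suppose that $\int\varphi\,\partial u\,dv\le E(t,x)$ for all admissible $\varphi$, where $0\le E\in L^1$. Put $X=\|u(t_1)\|_{L^1}+\|E\|_{L^1}$. Then
\[
\sup_{[t_1,t_2]}\|u(t)\|_{L^1}\le X,\qquad \int_{t_1}^{t_2}\!\!\int|u|_{2/3,-2}^{4/3}\,dxdt\le CX^{4/3},
\]
where $C$ is an absolute constant.
\end{lemm}

\begin{proof}
The choice $\varphi=1$ gives the first bound. It also shows that $E_1=E-\int\partial u\,dv$ is nonnegative, with $\|E_1\|_{L^1}\le X$.

Let $z=(1,v)\in\RR^4$. For a small absolute constant $\eta$, the functions $1\pm\eta z_j\jp v^{-2}$ are admissible. Therefore
\[
\Big|\int z_j\jp v^{-2}\,\partial u\,dv\Big|\le E_1/\eta,\qquad j=0,\dots,3 .
\]
Put $\tilde u=\jp v^{-2}u$ and $T(t,x)=\one_{[t_1,t_2]}(t)\int z\otimes z\,\tilde u\,dv$. The divergence of $T$ in $(t,x)$ consists of the integrals just estimated and of boundary terms at $t_1$ and $t_2$. Hence $\|\Div T\|_{\mathcal M}\le CX$.

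At a point $(t,x)$ where $u\not\equiv0$, the matrix $T$ is positive definite, and $\int|T^{-1/2}z|^2\tilde u\,dv=4$. Central projection of $\{1\}\times\RR^3$ onto the unit sphere gives
\[
\int_{\RR^3}|T^{-1/2}z|^{-4}\,dv=\frac12\int_{\mathbb S^3}|T^{-1/2}\xi|^{-4}\,d\xi=\frac{|\mathbb S^3|}2(\det T)^{1/2}.
\]
By H\"older's inequality,
\[
\int\tilde u^{2/3}dv\le\Big(\int|T^{-1/2}z|^2\tilde u\,dv\Big)^{2/3}\Big(\int|T^{-1/2}z|^{-4}dv\Big)^{1/3}\le C(\det T)^{1/6}.
\]
Thus $|u|_{2/3,-2}^{4/3}\le C(\det T)^{1/3}$, and \eqref{serre} completes the proof.
\end{proof}

\subsection{Proof of the energy estimate}
For $q\in\{3,p\}$ let $u=|Wf_n|^q$. Then
\[
\partial u=q\lambda_nW^q\beta(f_n)\,Q_n(F_n,F_n)\in L^1_{\rm loc}([0,\infty);L^1(\RR^6)),\qquad
N_q^{4q/3}\le|u|_{2/3,-2}^{4/3}.
\]
Lemma \ref{disp} with $E=\frac32\int|\partial u|\,dv$ shows that $S(t)=\int_0^t\!\int\cD\,dxd\tau$ is finite, and hence continuous.

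By Proposition \ref{point}, we may also apply the lemma with $E=C(\cD+(\lambda_nD_n)^{1/2}\cD^{1/2})$. Write $\cH_0=\cH(F_0)$. By \eqref{entn}, the integral of $E$ over $[0,t]\times\RR^3$ is at most $C(S+\cH_0^{1/2}S^{1/2})$. Therefore
\begin{align}
\cE(f_n(t))&\le\cE(f_0)+C\big(S+\cH_0^{1/2}S^{1/2}\big),\label{e1}\\
S^{3/4}&\le C\big(\cE(f_0)+S+\cH_0^{1/2}S^{1/2}\big).\label{e2}
\end{align}
Let $X_0=\cE(f_0)+\cH_0^{3/2}$. Since $\cH_0^{1/2}S^{1/2}\le\eta S^{3/4}+C_\eta\cH_0^{3/2}$, inequality \eqref{e2} gives $S^{3/4}\le C(X_0+S)$. As $S(0)=0$ and $X_0$ is small, continuity yields $S(t)\le CX_0^{4/3}$ for all $t$. Then \eqref{e1} gives
\[
\cE(f_n(t))\le\cE(f_0)+CX_0^{4/3}+C\cH_0^{1/2}X_0^{2/3}\le2\,\cE(f_0)+C\cH_0^{3/2}.
\]
This proves Proposition \ref{energy}.\qed

\subsection{Passage to the limit}
By \eqref{taylor}, for $\chi\in C^2_b(\RR^3_v)$,
\[
|\cA_n\chi|\lesssim\|\chi\|_{C^2}\,|v-v_*|^{\gamma+1}\jp{v-v_*}.
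\]
After division by $WW_*$, the right side belongs to $L^{3/2}(\RR^6)$. So $\cA_n\chi/(WW_*)\to\cA\chi/(WW_*)$ in $L^{3/2}$, and
\[
\Big|\int Q_n(F_n,F_n)\chi\,dv\Big|\lesssim\|\chi\|_{C^2}|WF_n|_3^2 .
\]
In particular $\partial F_n$ is bounded in $L^\infty_tL^{3/2}_{x,\rm loc}H^{-4}_v$, and $F_n$ is equicontinuous in time with values in distributions. Along a subsequence, $Wf_n(t)\rightharpoonup Wf(t)$ in $L^3\cap L^p$ for every $t$. The limit is weakly continuous, $F=\mu+f\ge0$, and \eqref{stab} and \eqref{stri} hold by lower semicontinuity.

We recall the averaging lemma of \cite{DLM}. Suppose that $F_n$ is bounded in $L^{3/2}_{\rm loc}$, and that $\partial F_n$ is a finite sum of $v$-derivatives of functions bounded in $L^{3/2}_{\rm loc}$. Then $\int F_n\chi\,dv$ is relatively compact in $L^{3/2}_{\rm loc}$ for every $\chi\in C_c^\infty(\RR^3_v)$. By the $L^3$ bound, our averages converge in $L^2_{\rm loc}$. Finite sums of products $\chi_1(v)\chi_2(v_*)$ are dense in $WW_*L^{3/2}$, so
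\[
\iint F_n(F_n)_*\cA_n\chi\,dvdv_*\longrightarrow\iint FF_*\cA\chi\,dvdv_*\quad\text{in }L^1_{\rm loc}(dtdx).
\]
These functions are bounded in $L^{3/2}_{\rm loc}$, and $\lambda_n\to1$ locally in measure. Hence $F$ solves \eqref{BE}.

In the same way, $\lambda_nF_n(F_n)_*\rightharpoonup FF_*$ in $L^{3/2}_{\rm loc}$. For $j\le n$ we have $D_n\ge D_j$, and $D_j$ is a convex, one-homogeneous functional of $FF_*$. Let $n\to\infty$ and then $j\to\infty$ in \eqref{entn}. This gives \eqref{entropy}.

\subsection{Comparison with regular solutions}
Let $G$ be a regular solution on $[0,T]$ with datum $F_0$. Taylor's formula in $\sigma$ and the conservation of energy give
\[
\big|\Av\big((G_1)'_*G_2'-(G_1)_*G_2\big)\big|\lesssim\theta^2\jp{v-v_*}^2[G_1][G_2]\,e^{-(\jp v+\jp{v_*})/2}.
\]
Hence $Q_n(G,G)\to Q(G,G)$ pointwise. Since $Q_n(\mu,\mu)=0$, we also have $|Q_n(G,G)|\le C_G[G-\mu]e^{-\jp v/3}$. By dominated convergence, the error $\mathcal R_n=\lambda_nQ_n(G,G)-Q(G,G)$ satisfies $\|W\mathcal R_n\|_{L^1(0,T;L^3)}\to0$.

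The difference $r=F_n-G$ solves
\[
\partial r=\lambda_n\big(Q_n(F_n,r)+Q_n(r,G)\big)+\mathcal R_n .
\]
Apply Proposition \ref{key} with $q=3$ and $\pi=0$, and note that $|F_n|_{2p/3,m}\lesssim1+\cD(f_n)^{1/4}$. We find that $u=|Wr|^3$ satisfies the hypothesis of Lemma \ref{disp} with
\[
E=\big(C_G+C\cD(f_n)^{1/4}\big)|Wr|_{2,-1}^3+C|Wr|_3^2\,|W\mathcal R_n|_3,
\]
where $C$ does not depend on $G$. For $[t_1,t_2]\subset[0,T]$, the quantity
\[
Z=\sup_{[t_1,t_2]}\|Wr\|_{L^3}^3+\Big(\int_{t_1}^{t_2}\!\!\int|Wr|_{2,-1}^4\,dxdt\Big)^{3/4}
\]
is finite. Since $|Wr|_{2,-1}\lesssim|Wr|_3$, Lemma \ref{disp} and Proposition \ref{energy} give
\[
Z\le C\|Wr(t_1)\|_{L^3}^3+\big(C_G(t_2-t_1)+CX_0^{1/3}\big)Z+CZ^{2/3}\|W\mathcal R_n\|_{L^1(0,T;L^3)}.
\]
The middle term is absorbed if $\varepsilon_0$ is small, independently of $G$, and $t_2-t_1$ is small, depending on $G$. As $Wr(0)\to0$ in $L^3$, finitely many steps show that $W(F_n-G)\to0$ in $L^\infty(0,T;L^3)$. Hence $F=G$ on $[0,T]$, and Theorem \ref{main} is proved.\qed

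\section{Optimality of the exponent}

Below $L^3$, a small datum can be so dense that it relaxes to local Maxwellians before it moves. We choose a velocity profile for which this relaxation must increase the weighted norm.

Fix $2\le q<3$, and let $q'$ be the conjugate exponent. Given $R\ge1$, put $L=k+\kappa\log R$ and
\[
\ell(F)=\int(|v|^2-R^2)F\,dv,\qquad \Gamma=\sup\Big\{\frac{\ell(M)}{|WM|_q}:\ M\text{ a Maxwellian}\Big\}>0 .
\]

\begin{lemm}\label{shell}
There is $0\le\psi\in C_c^\infty(\RR^3)$ with $\ell(\psi)\ge2cL\,\Gamma|W\psi|_q>0$, where $c>0$ is an absolute constant.
\end{lemm}

\begin{proof}
All constants in this proof are absolute. Let $w(y)$ be the value of $W$ at $|v|=y$. Then $yw'/w\ge L/2$ for $y\ge R$, and $yw'/w\le3L$ for $y\le2R$. Choose $0\le\psi\le1$, supported in the shell $1+1/L\le|v|/R\le1+2/L$ and equal to $1$ on half of its volume. Then
\[
\frac{\ell(\psi)}{|W\psi|_q}\gtrsim\frac{R^{2+3/q'}}{w(R)}\,L^{-1-1/q'} .
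\]

Let $M$ have mass $1$, mean velocity $u$ and temperature $\tau^2$. Put $y^2=|u|^2+3\tau^2$, so that $\ell(M)=y^2-R^2$. We may assume $y>R$. Consider a ball of radius $\tau$ whose centre lies at distance $4\tau$ from $u$ and at distance $|u|+4\tau$ from the origin. On it, $M\gtrsim\tau^{-3}$ and $|v|\ge y+\tau$. Hence $|WM|_q\gtrsim\tau^{-3/q'}w(y+\tau)$. Writing $y+\tau=R(1+a)$, we obtain
\[
\Gamma\lesssim\frac{R^{2+3/q'}}{w(R)}\,\sup_{a>0}\frac{a^{1+3/q'}(2+a)}{(1+a)^{L/2}}\lesssim\frac{R^{2+3/q'}}{w(R)}\,L^{-1-3/q'} .
\]
The ratio of the two bounds is $L^{2/q'}\ge L$.
\end{proof}

\begin{lemm}\label{soft}
For every $\eta>0$ there is $C_\eta$ such that, for all $F\ge0$ with $WF\in L^q(\RR^3)$,
\[
\ell(F)\le\Gamma|WF|_q+\eta\big(1+|WF|_q^q\big)+C_\eta D(F).
\]
\end{lemm}

\begin{proof}
Suppose that $F_j$ violates the inequality with $C_\eta=j$. Since $\ell(F)\le C|WF|_q$, the sequence $WF_j$ is bounded in $L^q$, and $D(F_j)\to0$. Along a subsequence $WF_j\rightharpoonup WF$, and then $F_j(F_j)_*\rightharpoonup FF_*$ in $L^q(\RR^6)$. By convexity $D(F)=0$, so $F$ is a Maxwellian or zero. Hence
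\[
\lim\ell(F_j)=\ell(F)\le\Gamma|WF|_q\le\Gamma\liminf|WF_j|_q .
\]
This contradicts $\ell(F_j)\ge\Gamma|WF_j|_q+\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Choose $R$ so that $K\le cL$; for $\kappa=0$ take $R=1$. Let $\psi$ be given by Lemma \ref{shell}, normalized by $|W\psi|_q=1$. Fix $0\le\chi\in C_c^\infty(\RR^3_x)$ with $\|\chi\|_{L^q}=1$. For small $\varepsilon>0$ put
\[
f_0=A\,\chi(x/\varepsilon)\,\psi(v),\qquad A=\delta\varepsilon^{-3/q}.
\]
Then $\|Wf_0\|_{L^q}=\delta$, and $\cH(F_0)\le CA\varepsilon^3\log A\to0$ as $\varepsilon\to0$. Here and below, constants do not depend on $\varepsilon$.

Suppose that, along a sequence $\varepsilon\to0$, there are weak solutions with $\|Wf(t)\|_{L^q}\le K\delta$ for $t\le\varepsilon$. Define $\tilde F(t,x,v)=A^{-1}F(\varepsilon t,\varepsilon x,v)$. Then $\|W(\tilde F(t)-\mu/A)\|_{L^q}\le K$ for $t\le1$. By \eqref{entropy} and $q<3$,
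\[
\int_0^1\!\!\int D(\tilde F)\,dxdt\le\frac{\cH(F_0)}{A^2\varepsilon^4}\le\frac{C\log A}{A\varepsilon}\longrightarrow0 .
\]

The weight $W$ allows us, after truncation in $v$, to use $\chi(x)^{q-1}(|v|^2-R^2)$ as a test function. The collision term vanishes by symmetry in $v$ and $v_*$, and the transport term is bounded. Hence
\[
\int\chi^{q-1}\ell(\tilde F(t))\,dx\ge\ell(\psi)-Ct-o(1),\qquad 0\le t\le1 .
\]
On the other hand, $\|\chi^{q-1}\|_{L^{q'}}=1$. So Lemma \ref{soft} bounds the left side by
\[
\Gamma K+o(1)+C\eta+C_\eta'\int D(\tilde F(t))\,dx .
\]
Average over $t\in[0,t_0]$. Then let $\varepsilon\to0$, $\eta\to0$ and $t_0\to0$, in this order. We obtain $\ell(\psi)\le\Gamma K\le cL\Gamma$, which contradicts Lemma \ref{shell}. So the datum $f_0$ has the required property for all sufficiently small $\varepsilon$.
\end{proof}

\end{document}
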